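\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tube}{tube}
\DeclareMathOperator{\mult}{mult}
\title[Density of affine lines]{Affine lines are Zariski dense in the complement of every smooth Calabi--Yau hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
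For every smooth hypersurface $B$ of degree $n+1$ in $\PP^n$, $n\geq2$, we show that infinitely many prime divisors are swept out by curves $C$ such that the normalization of $C\setminus B$ is $\A^1$. In particular, these curves are Zariski dense. We prove the same for every smooth anti-canonical divisor in a smooth Fano complete intersection. No generality assumption is made.
\end{abstract}

\maketitle

\section{Introduction}

Rational curves are expected to be Zariski dense in a simply connected projective Calabi--Yau manifold. This is known for all projective K3 surfaces \cite{CGL}. In higher dimensions, the method of Clemens \cite{Cl} gives density in a \emph{very general} Calabi--Yau hypersurface \cite{HT}. It says nothing about a given hypersurface, for example one defined over a number field: under specialization, the curves might all break up and fall into one fixed divisor.

In this paper we overcome this difficulty for the logarithmic version of the problem. Let $X$ be a Fano manifold of dimension $n\geq2$ over $\CC$ and $B$ a smooth anti-canonical divisor. We call a curve $C\subset X$ an affine line if the normalization of $C\setminus B$ is $\A^1$. Takahashi \cite{T} studied these curves for a plane cubic $B$ and showed that they exist in every degree. Other surfaces are treated in \cite{CZ}. In general, affine lines are expected to move in families of dimension $n-2$, and they never cover $X$. So the most one can ask is that they sweep out infinitely many divisors.

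We prove that \emph{this holds for every smooth Fano complete intersection $X$ in a projective space and every smooth anti-canonical divisor $B$} (Theorem 4.4 and Corollary 5.1). The case $X=\PP^n$ is included.

The result has an arithmetic meaning, as in \cite{Be} and \cite{T}. If $F$ is any nonsingular form of degree $n+1$ in $n+1$ variables, then the nonconstant polynomial solutions of $F=1$ are Zariski dense in that affine hypersurface (Corollary 5.2). Hence, whatever proper closed subset is removed, the number of remaining $S$-integral solutions grows at least like a power of the height over some number field (Corollary 5.3).

For a plane cubic, the reason that there are infinitely many affine lines is that their points of contact with $B$ are torsion points of unbounded order. We recall this in \S1. Our main idea is that the order of a torsion point has a substitute in all dimensions. The points of contact of affine lines of degree $d$ fill a divisor $W_d\subset B$. We show, for odd $d\geq 3$, that the holomorphic volume form of $B$ has integral $h/d$ over some chain with boundary in $W_d$, where $h\neq0$ is independent of $d$. Unlike the irreducibility of a curve, such a relation survives every specialization (\S3). So it is enough to establish it near one singular complete intersection, which is fibered by del Pezzo surfaces (\S4). The integrals over chains with boundary in a fixed divisor form a finitely generated group, and therefore no fixed divisor contains all the $W_d$.

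For special $B$, a component of $W_d$ may come from limit curves that lie inside $B$. In \S2 we show, for any Fano manifold, that all but finitely many uniruled divisors of $B$ lie in divisors swept out by honest affine lines. For $n=3$, one could combine this with \cite{CGL} in place of the periods. Our argument needs no information on the existence of rational curves in $B$, and this is why it works for $n\geq4$.

Several ingredients have precedents. Deforming curves from surfaces inside a singular variety is the method of \cite{Cl} and \cite{HT}. The relation between orders of contact and the volume form of $B$ appears in \cite{V1}. Loci of points of maximal contact were studied in \cite{Ba} as constant cycle divisors, and our denominators are analogous to the order of a constant cycle curve on a K3 surface \cite{Hu}. On surfaces, points of intersection with $B$ are merged one at a time in \cite{X} and \cite{CZ}.

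\section{Case $n=2$}

We work over $\CC$. The degree of a curve $C\subset X$ means $B\cdot C$.

\begin{definition}
An irreducible reduced curve $C\subset X$ is an \emph{affine line} if the normalization of $C\setminus B$ is isomorphic to $\A^1$. The unique point of $C\cap B$ is its \emph{contact point}. An irreducible algebraic family of curves \emph{sweeps out} the closure of the union of its members. A prime divisor of $X$ is \emph{$\A^1$-ruled} if it is swept out by a family of affine lines.
\end{definition}

We use two known facts, valid in any dimension.

\begin{lemma}[{\cite[Proposition 1.1]{T}}]
No family of affine lines sweeps out $X$.
\end{lemma}

\begin{proof}
Otherwise there are a smooth variety $S$ of dimension $n-1$ and a dominant map $S\times\PP^1\to X$ under which the inverse image of $B$ is $S\times\{\infty\}$. A generator of $H^0(K_X+B)$ pulls back to a nonzero $n$-form with at most a simple pole along $S\times\{\infty\}$. This contradicts $H^0(K_{\PP^1}+[\infty])=0$.
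\end{proof}

In the same way, $K_B=0$ shows that no family of rational curves sweeps out $B$.

\begin{lemma}[{\cite[Proposition 3.5]{T}, \cite[\S5]{KM}}]
Let $\mathcal X\to T$ be a smooth quasi-projective morphism of relative dimension $n$, and let $\mathcal B$ be a divisor, smooth over $T$, with $K_{\mathcal X/T}+\mathcal B\sim0$. Consider the scheme of pairs $(t,f)$, where $f:\PP^1\to X_t$ satisfies $f^*B_t=d[\infty]$. It is smooth over $T$ of relative dimension $n$ at every point where $H^1(f^*T_{X_t}(-\log B_t))=0$. \qed
\end{lemma}

The following is a variant of \cite[Lemma 2.2 and Proposition 2.3]{T}.

\begin{proposition}
For $e=3$ and for $e=4$, there are a del Pezzo surface $S$ of degree $e$ and a smooth anti-canonical curve $E\subset S$ with the following property. For every odd $d\geq3$ there is a class $\beta_d$ of degree $d$ such that, for each $P\in E$ with $dP\sim\beta_d|_E$, there is a smooth rational curve $C_P\in|\beta_d|$ with $C_P|_E=dP$. Moreover, $H^1(C_P,T_S(-\log E)|_{C_P})=0$.
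\end{proposition}

\begin{proof}
Take a smooth plane cubic $E$ and $9-e$ points on it which, together with the class $H$ of a line, are linearly independent in $\Pic E$. Let $S$ be the blow-up at these points, with exceptional curves $E_i$. Then $\Pic S\to\Pic E$ is injective. So no curve on $S$ is disjoint from $E$, and $-K_S=E$ is ample.

For $d=2j+3$, put $\beta=\beta_d=(j+1)H-jE_1$. We have $\beta\cdot E=d$, $\beta^2=d-2$ and $p_a(\beta)=0$, and Riemann--Roch gives $h^0(\beta)\geq d$. The class $\beta-E$ is not effective, since it has degree $-1$ against the nef class $H-E_1$. Thus $H^0(S,\beta)\to H^0(E,\beta|_E)$ is bijective, and there is $C_P\in|\beta|$ with $C_P|_E=dP$.

A component $C'$ of $C_P$ of degree $d'$ satisfies $C'|_E=d'P$, and hence $dC'\sim d'\beta$. Since $\beta\cdot(H-E_1)=1$, we get $d\mid d'$. So $C_P$ is irreducible and reduced, and therefore smooth and rational.

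Identify $(C_P,P)$ with $(\PP^1,\infty)$. The map $T_{\PP^1}(-\log\infty)\to T_S(-\log E)|_{C_P}$ vanishes nowhere. At $P$, this is because $\dd u/u$ pulls back with residue $d$, where $u$ is an equation of $E$. Thus $T_S(-\log E)|_{C_P}$ is an extension of $\OO(-1)$ by $\OO(1)$.
\end{proof}

\section{Rational curves in the boundary}

In this section $X$ is any Fano manifold of dimension $n\geq 2$ and $B$ is a smooth anti-canonical divisor.

\begin{proposition}
Among the prime divisors of $B$ that are swept out by rational curves, all but finitely many are contained in $\A^1$-ruled divisors of $X$.
\end{proposition}

\begin{proof}
Let $\Sigma\subset B$ be such a divisor, and let $d$ be the least degree of a family of rational curves that sweeps it out. Only finitely many $\Sigma$ have $d<n$, so we may assume $d\geq n$.

Let $H$ be the normalized space of irreducible reduced rational curves of degree $d$ in $X$, and $U\to H$ the universal $\PP^1$-bundle \cite[II.2.11--2.15]{Kl}. The space $H$ is finite over the locus of such curves in the Chow variety, and each of its components has dimension at least $d+n-3$.

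A family of rational curves in $B$ sweeps out an irreducible set of dimension at most $n-2$. If this set is not $\Sigma$, it misses a general point $y\in\Sigma$. So no rational curve in $B$ of degree less than $d$ passes through $y$. Curves of degree $d$ in $B$ through $y$ therefore cannot break, and we have:
\begin{equation}\tag{$*$}
\text{the members of $H$ that lie in $B$ and contain $y$ form a complete set.}
\end{equation}

Let $H_0$ be a component of $H$ containing a family that sweeps out $\Sigma$. We claim that its general member is not contained in $B$. Otherwise $H_0$ itself sweeps out $\Sigma$. By $(*)$ and bend-and-break, only finitely many members contain both $y$ and a given second point. So the members through $y$ form a family of dimension at most $n-3$, and $\dim H_0\leq 2n-6$. This contradicts $\dim H_0\geq d+n-3$.

Now consider an irreducible normal variety $Y$ with a finite morphism to the $j$-fold fiber product $U^j$ of $U$ over $H$. It carries a $\PP^1$-bundle $\pi:\mathcal C\to Y$, sections $p_1,\dots,p_j$ and a morphism $f:\mathcal C\to X$. Call $Y$ \emph{admissible} if the following hold.
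\begin{enumerate}
\item[(a)] $\dim Y\geq n-3+j$.
\item[(b)] On a general fiber of $\pi$, the $p_i$ are distinct and $f^{-1}(B)=\{p_1,\dots,p_j\}$.
\item[(c)] Some subfamily of $Y$ sweeps out $\Sigma$.
\end{enumerate}
An admissible $Y$ exists. Indeed, a general member of $H_0$ has $j\leq d$ points over $B$. Take a component, dominating $H_0$, of the space of orderings of these points, and normalize its closure in $U^j$. The result maps onto $H_0$.

Choose an admissible $Y$ with $j$ minimal. If $j=1$, its general member is an affine line. Then $Y$ sweeps out an irreducible set that strictly contains $\Sigma$. This set is a divisor by Lemma 1.2, and we are done. So assume $j\geq2$.

By (b), we can write
\[
 f^*B=\sum_i w_ip_i+\pi^*V,
\]
where $w_i>0$ and $V$ is an effective Cartier divisor on $Y$. The support of $V$ is the set of members contained in $B$. Let $\Delta=\sum_{i<i'}p_i^*(p_{i'})$ be the effective Cartier divisor along which the sections meet. If $\Delta'$ is a component of $\Delta$ not contained in $V$, then its normalization, with repeated sections deleted, satisfies (a) and (b) with a smaller $j$. Hence no subfamily of $\Delta'$ sweeps out $\Sigma$.

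By (c), some component of $V$ sweeps out $\Sigma$. Among such components, let $V_0$ be one for which
\[
 a=\mult_{V_0}\Delta\,/\mult_{V_0}V\geq0
\]
is largest. Let $q$ be a general point of $\pi^{-1}(V_0)$, so that $y=f(q)$ is a general point of $\Sigma$. We have $\dim\pi^{-1}(V_0)=\dim Y\geq n-1>\dim\Sigma$. By $(*)$, there is a complete irreducible curve through $q$ in $\pi^{-1}(V_0)\cap f^{-1}(y)$. Let $Q$ be its normalization. The map $Q\to Y$ is not constant, because $f$ is finite on each fiber of $\pi$.

All members parameterized by $Q$ lie in $B$ and contain $y$. Since $y$ is general, the image of $Q$ meets no $\Delta'$ as above, and it meets only those components of $V$ that sweep out $\Sigma$. Thus the $\QQ$-Cartier divisor $aV-\Delta$ is effective near the image of $Q$, and its support does not contain $\pi(q)$. It follows that
\begin{equation}\tag{2.1}
 \deg\Delta|_Q\leq a\deg V|_Q .
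\end{equation}

We compute on the ruled surface $\mathcal C\times_YQ$. It has a tautological section $\sigma$, which $f$ contracts to $y$. As $q$ is general, $\sigma$ differs from each $p_i$, and so $\sigma\cdot p_i\geq0$. From $\sigma\cdot f^*B=0$ we get
\[
 \deg V|_Q=-\sum_i w_i\,\sigma\cdot p_i\leq0 .
\]
The classes $f^*B-d\sigma$ and $p_i-\sigma$ are numerically multiples of a fiber. This gives
\[
 (f^*B)^2=-d^2\sigma^2,\qquad
 \deg\Delta|_Q=\sum_{i<i'}p_i\cdot p_{i'}
 =\sum_{i<i'}(\sigma\cdot p_i+\sigma\cdot p_{i'}-\sigma^2).
\]
The first equality shows $\sigma^2\leq0$. Then (2.1) and the second force $\sigma^2=0$ and $\sigma\cdot p_i=0$ for all $i$. Consequently $f^*B\equiv d\sigma$, $(f^*B)^2=0$ and $f^*B\cdot p_i=0$.

Since $B$ is ample, $f$ maps the ruled surface onto a single curve and each $p_i$ to a point. So $Q\to U^j$ is constant. This is a contradiction, as $Y\to U^j$ is finite.
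\end{proof}

\section{Relative periods}

We use semialgebraic chains with integer coefficients and relatively compact support. They compute the homology of compact semialgebraic pairs, have finite volume and satisfy Stokes' formula (\cite[Chapter 9]{BCR}, \cite{Ha}).

\begin{definition}
Let $B$ be a smooth projective variety of dimension $r$ with a holomorphic $r$-form $\omega$, and let $W\subsetneq B$ be a closed algebraic subset. We denote by $\Per(B,W)\subset\CC$ the group of integrals $\int_\Gamma\omega$, where $\Gamma$ is a semialgebraic $r$-chain whose boundary lies in $W$.
\end{definition}

The form $\omega$ is closed, and it vanishes on the complex strata of $W$. So $\Per(B,W)$ is a quotient of $H_r(B,W;\ZZ)$, and is \emph{finitely generated}. It increases with $W$.

\begin{lemma}
Let $\mathcal B\to T$ be a smooth projective family of $r$-dimensional varieties over a smooth connected quasi-projective variety, with a relative algebraic $r$-form $\omega$. Let $\mathcal W\subset\mathcal B$ be a closed algebraic subset containing no fiber, and let $g$ be a holomorphic function on the universal cover $\tilde T$. If $g(t)\in\Per(B_t,W_t)$ for all $t$ in a nonempty open subset of $\tilde T$, then this holds for all $t\in\tilde T$.
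\end{lemma}

\begin{proof}
Take a log resolution of $(\mathcal B,\mathcal W)$ that is an isomorphism outside $\mathcal W$. Over a dense Zariski open set $T'\subset T$, it is a smooth family with a relative normal crossing divisor $\mathcal D$. So the groups $H_r(B_t,W_t;\ZZ)$ form a local system on $T'$. The corresponding de Rham cohomology is computed by the relative complex $\Omega^\bullet(\log\mathcal D)(-\mathcal D)$, whose last term is $\Omega^r$. Hence $\int_{\Gamma_t}\omega_t$ is holomorphic in $t$ for each local section $\Gamma$ of the local system.

Let $\tilde T'\subset\tilde T$ be the inverse image of $T'$. It is connected. On a small ball in $\tilde T'$ where the hypothesis holds, there are countably many sections $\Gamma$. By Baire's theorem, one of them satisfies $\int_{\Gamma_t}\omega_t=g(t)$ identically. Analytic continuation gives the assertion on $\tilde T'$.

Now let $t_0\in\tilde T$ be arbitrary. Choose an arc $t_\rho$, $0\leq\rho\leq1$, starting at $t_0$, which lifts an injective semialgebraic arc in $T$ and lies in $\tilde T'$ for $\rho>0$. After shortening it, $(\mathcal B,\mathcal W)$ is semialgebraically trivial over $(0,1]$, by Hardt's theorem \cite[Theorem 9.3.2]{BCR}. We obtain a semialgebraic family of relative cycles $\Gamma_\rho$, $0<\rho\leq1$, with $\int_{\Gamma_\rho}\omega=g(t_\rho)$.

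Let $V_\rho$ and $A_\rho$ be the chains traced out over $(0,\rho]$ by these relative cycles and by their boundaries. Then
\[
 \partial V_\rho=\Gamma_\rho-A_\rho-\Gamma_0,
\]
where $\Gamma_0$ is a semialgebraic chain in $B_{t_0}$ that does not depend on $\rho$. Taking boundaries again, we see that $\partial\Gamma_0$ lies in the closure of $A_\rho$, and hence in $W_{t_0}$.

The volumes of $V_\rho$ and $A_\rho$ are finite, and so they tend to $0$ with $\rho$. Extend $\omega$ to a $C^\infty$ form on $\mathcal B$. Stokes' formula gives $\int_{\Gamma_0}\omega=\lim_{\rho\to0}\int_{\Gamma_\rho}\omega=g(t_0)$.
\end{proof}

Next we give a form of Abel's theorem. For the rest of this section, $X$ is any complex manifold of dimension $n$, and $B$ is a smooth hypersurface with normal bundle $N_B$. Let $N_B^\times$ be the complement of the zero section. Let $\Omega$ be an $n$-form that is holomorphic except for a simple pole along $B$, with residue $\omega$. For $\lambda\in H_{n-1}(B,\ZZ)$, the circle bundle over $\lambda$ gives a class $\tube(\lambda)\in H_n(X\setminus B,\ZZ)$, and
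\begin{equation}\tag{3.1}
 \int_{\tube(\lambda)}\Omega=\pm2\pi\sqrt{-1}\int_\lambda\omega .
\end{equation}

Fix a coordinate $s$ on $\PP^1$ that vanishes at $\infty$. If $f:\PP^1\to X$ satisfies $f^*B=d[\infty]$, then near $\infty$ the canonical section of $\OO(B)$ pulls back to $s^d$ times a nonvanishing section. Its value at $\infty$ is a point of $N_B^\times$, which we call the \emph{leading coefficient} of $f$.

\begin{definition}
Let $M$ be a closed oriented $C^\infty$ manifold of real dimension $n-2$. A \emph{bridge} of order $d$ over $M$ consists of $C^\infty$ maps
\[
 f_0,f_1:M\times\PP^1\to X,\qquad \nu:M\times[0,1]\to N_B^\times,
\]
such that each $f_i(m,\cdot)$ is holomorphic, pulls $B$ back to $d[\infty]$ and has leading coefficient $\nu(m,i)$. We write $\Gamma:M\times[0,1]\to B$ for the projection of $\nu$.
\end{definition}

A bridge has a class $\xi\in H_n(X\setminus B,\ZZ)$, defined as follows. Choose a $C^\infty$ retraction $p$ of a neighborhood of $B$ onto $B$, and a $C^\infty$ isomorphism of complex line bundles $\OO(B)\cong p^*N_B$ that is the identity on $B$. The canonical section of $\OO(B)$ then identifies a neighborhood of $B$ with one of the zero section in $N_B$. Near $M\times\{\infty\}$ we have $f_i(m,s)=s^d\nu_i(m,s)$, where $\nu_i$ is a $C^\infty$ map to $N_B^\times$ with $\nu_i(m,0)=\nu(m,i)$.

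For small $\rho$, remove $\{|s|<\rho\}$ from both copies of $M\times\PP^1$. Join the two boundaries by the three cylinders
\begin{equation}\tag{3.2}
 s^d\nu_0(m,\tau s),\qquad s^d\nu(m,\tau),\qquad s^d\nu_1(m,\tau s)
 \qquad(m\in M,\ |s|=\rho,\ 0\leq\tau\leq1).
\end{equation}
This gives a map $M\times S^2\to X\setminus B$, and $\xi$ is its class. Different choices give homotopic maps, and the construction is continuous under deformations of $X$, $B$ and the bridge. The image of $\xi$ in $H_n(X,\ZZ)$ is $\pm([f_1]-[f_0])$.

\begin{lemma}
If $f_0^*\Omega$ and $f_1^*\Omega$ vanish on $M\times\A^1$, then
\[
 \int_\xi\Omega=\pm2\pi\sqrt{-1}\;d\int_{M\times[0,1]}\Gamma^*\omega .
\]
\end{lemma}

\begin{proof}
Only the cylinders (3.2) contribute. Put $s=\rho e^{\sqrt{-1}\theta}$ and let $\rho\to0$, which does not change the left side. Locally, $\Omega=(\dd u/u)\wedge\eta$, where $u$ is an equation of $B$ and $\eta|_B=\omega$.

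On each cylinder, $u/s^d$ converges in the $C^1$ sense to a nonvanishing function of $(m,\tau)$. So $\dd u/u$ converges to $d\sqrt{-1}\,\dd\theta$ plus a form pulled back from $M\times[0,1]$. On the two outer cylinders, $\eta$ converges to an $(n-1)$-form pulled back from $M$, which is zero. On the middle one, it converges to $\Gamma^*\omega$. Since $M\times[0,1]$ has no nonzero $n$-form, $\Omega$ converges there to $d\sqrt{-1}\,\dd\theta\wedge\Gamma^*\omega$.
\end{proof}

\section{Affine lines in complete intersections}

Fix $n\geq2$ and positive integers $d_1,\dots,d_k$ with $\sum(d_j-1)=n$, and put $N=n+k=\sum d_j$. Let $T_1$ be the affine space of tuples $t=(F_1,\dots,F_k)$ of forms of these degrees in $x_0,\dots,x_N$. Let $X_t\subset\PP^N$ be their zero scheme, and let $B_t=X_t\cap\{x_0=0\}$.

Let $X_t^{\sm}$ be the open set where $X_t$ is smooth of dimension $n$ and transversal to $\{x_0=0\}$, and put $B_t^{\sm}=B_t\cap X_t^{\sm}$. Taking residues of
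\[
 \frac{\sum_i(-1)^ix_i\,\dd x_0\wedge\dots\wedge\widehat{\dd x_i}\wedge\dots\wedge\dd x_N}{x_0F_1\cdots F_k},
\]
we get a logarithmic volume form $\Omega_t$ on $X_t^{\sm}$ and a volume form $\omega_t$ on $B_t^{\sm}$.

Let $T\subset T_1$ be the dense open set where $X_t^{\sm}=X_t$, let $\tilde T$ be its universal cover, and let $\mathcal B\to T$ be the family of the $B_t$. For $t\in T$, $X_t$ is a Fano manifold and $B_t$ is anti-canonical.

Consider the pairs $(t,f)$ with $t\in T_1$, $f:\PP^1\to X_t^{\sm}$, $f^*B_t=d[\infty]$ and $H^1(f^*T_{X_t}(-\log B_t))=0$. By Lemma 1.3, they form a scheme that is smooth over $T_1$ of relative dimension $n$. The automorphism group of $(\PP^1,\infty)$ acts with two-dimensional orbits. So, for fixed $t$, the map $f\mapsto f(\infty)$ has rank at most $n-2$.

\begin{definition}
Let $\mathcal M_d$ be the open subscheme where this rank is $n-2$. Let $\mathcal W_d\subset\mathcal B$ be the closure of the set of points $(t,f(\infty))$ with $(t,f)\in\mathcal M_d$ and $t\in T$. We write $\mathcal M_{d,t}$ and $W_{d,t}$ for the fibers.
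\end{definition}

Every component of $\mathcal W_d$ is a divisor. The evaluation map $\mathcal M_{d,t}\times\A^1\to X_t$ is invariant under the same group, and so it has rank at most $n-1$. Therefore
\begin{equation}\tag{4.1}
 \text{$\Omega_t$ pulls back to zero on $\mathcal M_{d,t}\times\A^1$.}
\end{equation}

\begin{proposition}
There is a flat family of classes $\lambda_t\in H_{n-1}(B_t,\ZZ)$, $t\in\tilde T$, such that $h(t)=\int_{\lambda_t}\omega_t$ has the following properties.

{\rm(1)} $h$ is not identically zero.

{\rm(2)} For every odd $d\geq3$, we have $h(t)/d\in\Per(B_t,W_{d,t})$ on some nonempty open subset of $\tilde T$.
\end{proposition}

\begin{proof}
We use the following consequence of the implicit function theorem. A smooth family of pairs, proper or not, is differentiably trivial near any compact subset of a fiber. So cycles, and homologies between them, persist in nearby fibers.

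\smallskip
(a) \emph{A special member.}
Choose integers $1\leq e_j\leq d_j$ with $\sum(e_j-1)=2$, and put $m_j=d_j-e_j$, so that $\sum m_j=n-2$. Up to order, $(e_j)$ is $(3,1,\dots,1)$ or $(2,2,1,\dots,1)$. So we can write one of the surfaces of Proposition 1.4 as
\[
 S=\{G_1=\dots=G_k=0\}\subset\PP^{k+2},\qquad E=S\cap\{x_0=0\},
\]
where $G_j$ is a form of degree $e_j$ in $x=(x_0,\dots,x_{k+2})$. Denote the other $n-2$ coordinates of $\PP^N$ by $y_{ji}$, $1\leq i\leq m_j$.

For each $j$ with $m_j>0$, choose a very general form $A_j(x)$ of degree $e_j$ and very general linear forms $L_{ji}(x)$, $1\leq i\leq m_j$. Let $\Theta\subset\PP^{k+2}$ be the set where, for some $j$, two of $A_j,L_{j1},\dots,L_{jm_j}$ vanish. Then $\Theta\cap S$ is finite, and it is disjoint from $E$ and from the countably many curves $C_P$ of Proposition 1.4. Define a point $*\in T_1$ by
\[
 F_j=G_j\prod_iy_{ji}-A_j\prod_iL_{ji}\quad(m_j>0),\qquad F_j=G_j\quad(m_j=0).
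\]

For $a\in\CC^k$, let $S_a\subset\PP^{k+2}$ be defined by $G_j=a_jA_j$, where $A_j=0$ if $m_j=0$. Let $E_a=S_a\cap\{x_0=0\}$. For $a$ in a small ball, $S_a$ and $E_a$ are smooth and $E_a\cap\Theta=\emptyset$. They carry residue forms $\Omega_{S_a}$ and $\omega_{E_a}$ as above.

For $c=(c_{ji})\in(\CC^\times)^{n-2}$, put $a_j(c)=\prod_ic_{ji}$ if $m_j>0$, and $a_j(c)=0$ otherwise. Fix a small $\varepsilon_0$, and let
\[
 \mathcal S=\{(x,c)\mid 0<|c_{ji}|<\varepsilon_0,\ x\in S_{a(c)}\setminus\Theta\}.
\]
The formulas $y_{ji}=L_{ji}(x)/c_{ji}$ define a map $\Phi:\mathcal S\to X_*$.

This map is an open immersion into $X_*^{\sm}$, as we see by writing down its inverse. Fix $j$ with $m_j>0$. Near a point of the image where no $L_{ji}$ vanishes, put $c_{ji}=L_{ji}/y_{ji}$. Then $F_j$ is a unit times $G_j-a_j(c)A_j$. Near a point where, say, $L_{j1}$ vanishes, $A_j$ and the other $L_{ji}$ are units. There we put
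\[
 c_{ji}=L_{ji}/y_{ji}\quad(i\geq2),\qquad c_{j1}=G_j/(A_jc_{j2}\cdots c_{jm_j}).
\]
Then $G_j=a_j(c)A_j$, and $F_j$ is a unit times $c_{j1}y_{j1}-L_{j1}$.

Substituting $y_{ji}=L_{ji}/c_{ji}$ in the definition of $\Omega_*$ gives
\begin{equation}\tag{4.2}
 \Phi^*\Omega_*=\pm\,\Omega_{S_{a(c)}}\wedge\bigwedge_{j,i}\frac{\dd c_{ji}}{c_{ji}} .
\end{equation}

\smallskip
(b) \emph{The class $\lambda$.}
Fix a nonzero $\alpha\in H_1(E,\ZZ)$, and carry it to the curves $E_a$. For $0<\varepsilon<\varepsilon_0$, let $M_\varepsilon$ be the real torus $\{|c_{ji}|=\varepsilon\}$, of dimension $n-2$. The cycles $\alpha$ over $M_\varepsilon$ form a class $\lambda\in H_{n-1}(B_*^{\sm},\ZZ)$, which does not depend on $\varepsilon$. The integral $\int_\alpha\omega_{E_a}$ is holomorphic in $a$. So (4.2) and Cauchy's formula give
\[
 \int_\lambda\omega_*=\pm(2\pi\sqrt{-1})^{n-2}\int_\alpha\omega_E\neq0 .
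\]
The class $\lambda$ persists over a ball $\mathcal U\subset T_1$ around $*$. Choose a component of the inverse image of $\mathcal U\cap T$ in $\tilde T$, and extend $\lambda$ from it to a flat family on $\tilde T$. Then (1) holds by continuity. Note that nothing so far depends on $d$.

\smallskip
(c) \emph{A bridge in $S$.}
Fix an odd $d\geq3$ and a point $P_0\in E$ with $dP_0\sim\beta_d|_E$. Take a path in $E$ from $P_0$ along which $\omega_E$ has integral $\frac1d\int_\alpha\omega_E$. Its end point $P_1$ also satisfies $dP_1\sim\beta_d|_E$. Parameterize $C_{P_i}$ by $f_i:\PP^1\to S$ with $f_i(\infty)=P_i$, and lift the path to a path in $N_E^\times$ between the leading coefficients. This is a bridge over a point. Let $\xi_S\in H_2(S\setminus E,\ZZ)$ be its class.

Both curves have class $\beta_d$, so $\xi_S$ maps to zero in $H_2(S,\ZZ)$. By the Gysin sequence, $\xi_S=\tube(\alpha')$ for some $\alpha'\in H_1(E,\ZZ)$. Lemma 3.4 and (3.1) show that $\int_{\alpha'}\omega_E=\pm\int_\alpha\omega_E$. Since $E$ is an elliptic curve, $\alpha'=\pm\alpha$. Removing finitely many points from a $4$-manifold does not change $H_2$. Thus
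\begin{equation}\tag{4.3}
 \xi_S=\pm\tube(\alpha)\quad\text{in }H_2(S\setminus(E\cup\Theta),\ZZ).
\end{equation}

\smallskip
(d) \emph{A bridge in $X_*$.}
By Lemma 1.3 and Proposition 1.4, the $f_i$ extend to holomorphic families $f_{i,a}:\PP^1\to S_a\setminus\Theta$ with $f_{i,a}^*E_a=d[\infty]$, for $a$ near $0$. The path and the homology (4.3) extend as well. Take $\varepsilon$ small, depending on $d$. Letting $a=a(c)$ with $c\in M_\varepsilon$, and applying $\Phi$, we get a bridge in $X_*^{\sm}$ over $M_\varepsilon$. Its class is the product of $M_\varepsilon$ and $\xi_S$, that is, $\pm\tube(\lambda)$.

The curves of this bridge belong to $\mathcal M_d$. Indeed, along such a curve the logarithmic tangent bundle of $\mathcal S$ is an extension of a trivial bundle by $T_{S_a}(-\log E_a)$, so its $H^1$ vanishes. Also, the contact point $\Phi(f_{i,a(c)}(\infty),c)$ has rank $n-2$ as a holomorphic function of $c$.

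\smallskip
(e) \emph{A bridge in $X_t$.}
Since $\mathcal M_d\to T_1$ is smooth and $M_\varepsilon$ is compact, the two maps $M_\varepsilon\to\mathcal M_{d,*}$ deform to $C^\infty$ maps $M_\varepsilon\to\mathcal M_{d,t}$ for all $t$ near $*$. The map $\nu$ deforms with them. For $t\in T$ near $*$, we obtain a bridge in $X_t$ of class $\pm\tube(\lambda_t)$.

For fixed $t$, we may take these three maps to be semialgebraic as well as smooth. To do so, embed their targets in Euclidean spaces, approximate the maps by polynomials, correct the boundary values of $\nu$ by linear interpolation, and apply the nearest point retraction. This does not change the class.

By (4.1), Lemma 3.4 applies. Together with (3.1), it gives
\[
 d\int_{M_\varepsilon\times[0,1]}\Gamma^*\omega_t=\pm h(t).
\]
The boundary of $\Gamma$ consists of contact points of members of $\mathcal M_{d,t}$, and so it lies in $W_{d,t}$. This proves (2).
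\end{proof}

\begin{lemma}
Let $t\in T$. Every component of $W_{d,t}$ is a prime divisor of $B_t$. It is either swept out by rational curves or contained in an $\A^1$-ruled divisor of $X_t$.
\end{lemma}

\begin{proof}
Let $y\in W_{d,t}$. There are a discrete valuation ring $R$ and a point $f$ of $\mathcal M_d$ over its fraction field whose contact point specializes to $(t,y)$. After a finite extension, $f$ extends to a regular model of $\PP^1$ whose special fiber is a reduced tree of rational curves. The image of this fiber is a connected curve of degree $d$ containing $y$. So $y$ lies on the image $C$ of a component $C'$ that is not contracted.

Blow down the other components to get $\PP^1_R$, with special fiber $C'$. On it, $f$ is given by binary forms $g_0,\dots,g_N$ of degree $d$ over $R$, not all zero modulo the maximal ideal. The form $g_0$ is a scalar times a $d$-th power of a linear form. This is a closed condition, so the reduction of $g_0$ is zero or has only one root. The map $C'\to X_t$ is given by the reductions of the $g_i$, divided by their common factor. Therefore either $C\subset B_t$, or $C$ is an affine line with contact point $y$.

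Curves of these two kinds of degree at most $d$ form finitely many irreducible families. So a component $\Sigma$ of $W_{d,t}$ is contained in the set $Z$ swept out by one of these families. We have $\dim\Sigma\geq n-2$, since $\mathcal W_d$ is a divisor. For a family of the first kind, $Z\subsetneq B_t$, and so $Z=\Sigma$. For one of the second kind, $Z\not\subset B_t$, and $Z\neq X_t$ by Lemma 1.2. So $\dim Z=n-1$ and $\dim\Sigma=n-2$.
\end{proof}

\begin{theorem}
Let $X\subset\PP^N$ be a smooth complete intersection of dimension $n\geq2$ and type $(d_1,\dots,d_k)$ with $\sum d_j=N$, and let $B$ be a smooth hyperplane section. Then $X$ contains infinitely many $\A^1$-ruled divisors.
\end{theorem}

\begin{proof}
Write $(X,B)=(X_{t_0},B_{t_0})$ with $t_0\in T$, and assume that there are only finitely many such divisors. By Proposition 2.1, only finitely many prime divisors of $B$ are swept out by rational curves. By Lemma 4.3, there is then a single divisor $W\subset B$ that contains $W_{d,t_0}$ for all $d$.

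Also by Lemma 4.3, $\mathcal W_d$ contains no fiber. So Proposition 4.2 allows us to apply Lemma 3.2 to $g=h/d$. For every $t\in\tilde T$ over $t_0$, we get
\[
 h(t)/d\in\Per(B,W_{d,t_0})\subset\Per(B,W)\qquad\text{for all odd }d\geq3 .
\]
Since $\Per(B,W)$ is a finitely generated subgroup of $\CC$, it follows that $h(t)=0$ for every $t$ over $t_0$.

Let $H_{\mathrm{van}}$ be the kernel of the Gysin map $H^{n-1}(B,\QQ)\to H^{n+1}(X,\QQ)$. These spaces form a local system on $T$. Its complexification contains $[\omega_t]$ for every $t$, because $H^1(X_t,K_{X_t})=0$. By Lefschetz theory, $H_{\mathrm{van}}$ is irreducible under the monodromy of the smooth hyperplane sections of $X$ \cite[Theorem 3.27]{V2}. A loop of hyperplanes is induced by a loop of coordinate changes, so $H_{\mathrm{van}}$ is also irreducible under $\pi_1(T,t_0)$.

Let $I\subset H_{\mathrm{van}}$ be the annihilator of the classes $\lambda_t$, where $t$ runs over the points above $t_0$. It is invariant under $\pi_1(T,t_0)$. We have shown that $I\otimes\CC$ contains $[\omega_{t_0}]\neq0$. Hence $I=H_{\mathrm{van}}$, and $h$ vanishes identically on $\tilde T$. This contradicts Proposition 4.2(1).
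\end{proof}

\section{Applications of Theorem 4.4}

The first application uses a cyclic cover, as is done for the plane in \cite[\S2]{T}.

\begin{corollary}
Let $X$ be $\PP^n$ or a smooth Fano complete intersection of dimension $n$ in a projective space, with $n\geq2$. Let $B$ be any smooth anti-canonical divisor. Then $X$ contains infinitely many $\A^1$-ruled divisors. In particular, affine lines are Zariski dense in $X$, and their degrees are unbounded.
\end{corollary}

\begin{proof}
Write $X\subset\PP^{N-1}$, with coordinates $x_1,\dots,x_N$, and $-K_X=\OO(e)$. Since $X$ is projectively normal, $B$ is cut out by a form $F$ of degree $e$. Let $X'\subset\PP^N$ be defined by the equations of $X$ together with $x_0^e=F$. Then $X'$ and $B'=X'\cap\{x_0=0\}$ are smooth, and the degrees of the equations add up to $N$. So Theorem 4.4 applies to $(X',B')$.

The projection $X'\to X$ is finite, and $B'$ is the inverse image of $B$. So it takes affine lines to affine lines, and infinitely many $\A^1$-ruled divisors to infinitely many such divisors. The degrees are unbounded by Lemma 1.2.
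\end{proof}

\begin{corollary}
Let $K$ be a subfield of $\CC$, and let $F$ be a nonsingular form over $K$ of degree $n+1$ in $n+1\geq3$ variables. Let $Z$ be a proper closed subset, defined over $\bar K$, of the affine hypersurface $\{F=1\}$. Then there are polynomials $g_0,\dots,g_n\in\bar K[z]$, not all constant, such that $F(g_0,\dots,g_n)=1$ and the curve they define is not contained in $Z$.
\end{corollary}

\begin{proof}
Over $\CC$, this follows from Theorem 4.4 for the projective closure of $\{F=1\}$. For polynomials of bounded degree, the conditions define a constructible set over $\bar K$. If it has a complex point, it has a $\bar K$-point.
\end{proof}

\begin{corollary}
In Corollary 5.2, let $K$ be a number field. Then there are a finite extension $K'$, a finite set $S'$ of places of $K'$ and a number $a>0$ with the following property. For all large $R$, the equation $F=1$ has at least $R^a$ solutions in $S'$-integers that lie outside $Z$ and have height at most $R$.
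\end{corollary}

\begin{proof}
Choose $K'$ and $S'$ so that the coefficients of the $g_i$ are $S'$-integers, and substitute rational integers for $z$. The height grows polynomially in $|z|$, the parameterization has fibers of bounded size, and only finitely many values of $z$ give points of $Z$.
\end{proof}

\begin{remark}
The results of \S2 and \S3 apply to every Fano manifold with a smooth anti-canonical divisor. To extend Corollary 5.1 to all of them, the main thing missing is a substitute for the special member $X_*$ of Proposition 4.2. Our argument does not give density in the classical topology. Nor does it give potential density of integral points, since the field $K'$ above depends on $Z$.
\end{remark}

\end{document}
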